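# Sharp regularity of the Szegő and Bergman projections on the smooth worm domain, and a smooth pseudoconvex domain with no $L^q$ estimates

Claude

*Autonomous unpublished manuscript*

**Abstract.** On the smooth Diederich–Fornæss worm, the Szegő and Bergman projections are bounded on $H^s$, $s\ge0$, exactly when $s<\pi/(2\beta-\pi)$. For a generic interior pole, the reproducing kernels lie in no Sobolev space above this threshold. In particular the Szegő projection does not preserve $C^\infty$, and for $\beta>\pi$ the Bergman kernel with a generic fixed pole is unbounded. We also construct a smooth bounded pseudoconvex domain on which both projections are unbounded on $L^q$ for every $q\ne2$.

## 1. Introduction

Fix $\beta>\pi/2$ and put
$$r=\beta-\frac\pi2,\qquad \nu=\frac{\pi}{2r}=\frac{\pi}{2\beta-\pi}.$$
Let $\eta\ge0$ be smooth, even and convex, with $\eta^{-1}(0)=[-r,r]$. The worm domain [DF] is
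$$\Omega=\{(z,w):w\neq0,\ \rho:=|z-e^{i\log|w|^2}|^2-1+\eta(\log|w|^2)<0\}.$$
It is smooth, bounded and pseudoconvex. Its boundary $M$ is strictly pseudoconvex off the annulus $A=\{z=0,\ |\log|w|^2|\le r\}$. Let $B$ be the Bergman projection and $S$ the Szegő projection for surface measure $d\sigma$.

### Previous results

*The Szegő projection.* Monguzzi [M] proposed determining the regularity of $S$, and treated a non-smooth model as a first step. Monguzzi and Peloso [MP1, MP2] treated further models; see the survey [MP3]. For the smooth worm, Lanzani and Stein [LS] announced that for each $q\neq2$ there is a $\beta$ for which $S$ is unbounded on $L^q$. I know of no earlier proof of Sobolev or $C^\infty$ irregularity of $S$.

*The Bergman projection.* Barrett [B2] proved that $B$ is unbounded on $H^s(\Omega)$ for $s\ge\nu$. Christ [C] proved that $B$ does not preserve $C^\infty(\overline\Omega)$. In the other direction, the theorem of Berndtsson and Charpentier [BC] and Liu's computation of the Diederich–Fornæss index [L] give boundedness for $s<\pi/(4\beta)$, a bound smaller than $\nu/2$. Singular kernels with a fixed pole were known on non-smooth worms [Ki, KP] and on smooth non-pseudoconvex domains [B1].

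*Failure of all $L^q$ estimates.* Pseudoconvex domains whose Bergman or Szegő projection is $L^q$ bounded only for $q=2$ appear in [Z1, MZ, EM, KMPS]. They are non-smooth or unbounded. Zeytuncu [Z2] asks whether the Bergman projection of every smooth bounded pseudoconvex domain is $L^q$ bounded for $q$ near $2$.

### New results

In Theorem 1, function spaces are taken on $M$ for $S$ and on $\Omega$ for $B$. We write $k_p$ for the corresponding reproducing kernel with pole $p\in\Omega$.

**Theorem 1.** *The following hold on every worm, for both $S$ and $B$.*

*(a) For $s\ge0$, the projection is bounded on $H^s$ if and only if $s<\nu$.*

*(b) There is a holomorphic function $\Phi\not\equiv0$ on $\Omega$ such that, whenever $\Phi(p)\ne0$, the kernel $k_p$ lies in $H^s$ for every $s<\nu$ and for no $s>\nu$.*

*(c) For these $p$, the Szegő kernel $k_p$ is not in $L^q(M)$ if $1/q<1/2-\nu$, and the Bergman kernel $k_p$ is not in $L^q(\Omega)$ if $2/q<1-\nu$.*

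The "only if" in (a) for $B$ is Barrett's theorem. To my knowledge the other assertions are new.

The kernel $k_p$ is the projection of a smooth function: a Poisson kernel for $S$, and a radial bump in $C_c^\infty(\Omega)$ for $B$. Therefore
$$S(C^\infty(M))\not\subset H^s(M),\qquad B(C_c^\infty(\Omega))\not\subset H^s(\Omega)\qquad(s>\nu).$$
In particular, the canonical solution of $\bar\partial_b$ with smooth data need not be smooth.

The second theorem answers Zeytuncu's question negatively.

**Theorem 2.** *There is a smooth bounded pseudoconvex complete Hartogs domain in $\mathbb C^2$, strictly pseudoconvex off one circle, whose Bergman and Szegő projections are both unbounded on $L^q$ for every $q\in[1,\infty]\setminus\{2\}$.*

By [BSt], both projections of this domain are nevertheless bounded on every $H^s$, $s\ge0$.

I do not decide the borderline exponents in Theorem 1(b) and (c), or the exact $L^q$ range on the worm.

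### Method

We realize $S$ and $B$ as projections onto the kernel of a first-order operator on $M$, and microlocalize in the manner of Kohn. Two ideas are taken from Christ [C]. One is to compare with a dilation-invariant Dirichlet problem on the annulus. The other is to play estimates at non-exceptional exponents against failure of boundedness.

The main new steps are a sharp coercivity estimate, valid for all Fourier modes at once, and the construction of a CR distribution that annihilates every smooth function whose projection is too regular. The proof of Theorem 2, in Section 6, is independent of the rest.

## 2. Reduction to the boundary

An *operator of order $k$* is a classical pseudodifferential operator on $M$, and $\operatorname{WF}(C)$ is its microsupport. *Invariant* means invariant under the rotations $w\mapsto e^{i\theta}w$. All auxiliary operators and cutoffs are chosen invariant.

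### 2.1. Coordinates

Near $A$ use coordinates $(x,y,t)$, with $y\in\mathbb R/4\pi\mathbb Z$, given by
$$w=e^{(x+iy)/2},\qquad z=e^{ix}\Big(1-\sqrt{1-\eta(x)}\,\frac{2+it}{2-it}\Big).$$
Then $A=\{t=0,\ |x|\le r\}$. Let $A_0=\{t=0,\ x=0\}$ be its core circle.

Fix a smooth positive invariant density $dm$ equal to $dx\,dy\,dt/4\pi$ near $A$. Pairings, adjoints and divergences on $M$ refer to $dm$. Put $\Lambda=(1+d^*d)^{1/2}$, using the induced metric on covectors. Write $\|u\|_s=\|\Lambda^su\|$ and $C_s=\Lambda^sC\Lambda^{-s}$.

The field $Z_0=\rho_{\bar z}\partial_{\bar w}-\rho_{\bar w}\partial_{\bar z}$ spans $T^{0,1}M$. The function $1/\rho_{\bar z}$ has a smooth invariant logarithm near $A$, so it agrees there with a nowhere vanishing invariant $h\in C^\infty(M)$. Put $Z=\bar whZ_0=X_0+iY_0$, with $X_0,Y_0$ real. Near $A$ we have $Z=\partial_x+i\partial_y+c(x,t)\partial_t$, and the equation $Zz=0$ gives
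$$Z=\partial_x+i\partial_y-(it+t^2/2)\partial_t\qquad(|x|\le r).\tag{1}$$

Choose a real field $\Xi$, transverse to the complex tangent space and equal to $\partial_t$ near $A$. Write
$$[X_0,Y_0]=-\ell\,\Xi+aX_0+bY_0.\tag{2}$$
Here $a=b=0$ near $A$, and $\ell$ is a nonvanishing multiple of the Levi form. Where (1) holds, $\ell=t^2/2$. Hence $\ell>0$ on $M\setminus A$.

The characteristic set of $Z$ is $\Sigma=\Sigma^+\cup\Sigma^-$, where the sign is that of the covector on $\Xi$. Put
$$\Gamma=\Sigma^+|_A=\{\tau\,dt\text{ over }A:\tau>0\}.$$

### 2.2. Known facts

Let $K$ be the Poisson extension operator of $\Omega$. We use the following results.

**(F1)** For $s\ge0$, $K$ is an isomorphism from $H^{s-1/2}(M)$ onto the harmonic functions in $H^s(\Omega)$, and $K^*:H^s(\Omega)\to H^{s+1/2}(M)$ is bounded. The operator $K^*K$ is positive, invertible and elliptic of order $-1$, with principal symbol $(d\sigma/dm)/(2|\xi|)$. This is part of Boutet de Monvel's calculus [BM].

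**(F2)** A distribution $u$ satisfies $Zu=0$ if and only if $Ku$ is holomorphic (Bochner–Hartogs). The wave front set of such a holomorphic boundary value lies in one half of $\Sigma$. Here that half is $\Sigma^+$, since the side $\Omega$ corresponds to $\operatorname{Im}t>0$.

**(F3)** On the boundary of a smooth bounded pseudoconvex domain in $\mathbb C^2$, the unbounded operator $\bar\partial_b$ has closed range in $L^2$ [BSh, Ko] and in $H^s$ for every $s>0$ [KN].

By Stokes' theorem, $Z_0$ is divergence free for $d\sigma/|\nabla\rho|$. Thus $Z^*$ is obtained from $Z$ by complex conjugation and multiplication on both sides by nonvanishing smooth functions. Consequently (F3) holds for $Z^*$, and $Z^*u=0$ implies $\operatorname{WF}(u)\subset\Sigma^-$.

### 2.3. One operator for both projections

For $S$, put $\kappa=0$ and $G=(d\sigma/dm)^{1/2}$. For $B$, put $\kappa=\frac12$ and $G=(K^*K)^{1/2}$. In both cases $G$ is positive, invertible and elliptic of order $-\kappa$. Define
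$$D=GZG^{-1},\qquad S_0=\text{the orthogonal projection of }L^2(dm)\text{ onto }\ker D.$$

In the first case $S=G^{-1}S_0G$. In the second, $U=KG^{-1}$ is an isometry onto the harmonic functions in $L^2(\Omega)$, so $B=US_0U^*$ and $S_0=U^*BU$. By (F1), in either case the projection is bounded on $H^s$ exactly when $S_0$ is.

Define $e_p\in C^\infty(M)$ by $(KG^{-1}u)(p)=\langle u,e_p\rangle$. Then
$$k_p=KG^{-1}S_0e_p.\tag{3}$$

By Section 2.2, $D$ and $D^*$ have closed range in $L^2$, and
$$Du=0\Rightarrow\operatorname{WF}(u)\subset\Sigma^+,\qquad D^*u=0\Rightarrow\operatorname{WF}(u)\subset\Sigma^-.\tag{4}$$
Minimal and maximal domains agree by Friedrichs' lemma.

Write $C\equiv C'$ if $C-C'$ has order $0$ and its principal symbol vanishes on $\Gamma$. At points of $A$ the metric is $dt^2+\frac14e^x(dx^2+dy^2)$. So the principal symbol of $\Lambda^sG$ on $\Gamma$ is a constant multiple of $e^{x/2}\tau^{s-\kappa}$. By (1), the cotangent lift of $Z$ along $\Gamma$ is $\partial_x+i\partial_y+i\tau\partial_\tau$. The commutator formula therefore gives
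$$D_s\equiv Z-\tfrac12-i(s-\kappa).$$

Introduce the formally skew-adjoint operators
$$X=X_0+\tfrac12\operatorname{div}X_0+i(\kappa+\tfrac12),\qquad Y=Y_0+\tfrac12\operatorname{div}Y_0+\tfrac i2,$$
and put $T=-X+iY$. On $A$ we have $\operatorname{div}X_0=0$ and $\operatorname{div}Y_0=-1$. Hence $D_s\equiv X+iY-is$, and
$$(D_s)^*\equiv T+is,\qquad (D^*)_s\equiv T-is.\tag{5}$$

Fix $E$ of order $1$, elliptic on $\Sigma^-$, with $\operatorname{WF}(E)\cap\Sigma^+=\emptyset$. Put
$$P=DD^*+EE^*+e^{-\Lambda}.$$
This operator is elliptic off $\Sigma^+$. Define Hilbert spaces, with their graph norms, by
$$V=\{v\in L^2:D^*v,E^*v\in L^2\},\qquad W=\{v\in L^2:Xv,Yv\in L^2\}.$$
Smooth functions are dense in both, by Friedrichs' lemma. Let
$$V^s=\Lambda^{-s}V=\{v\in H^s:D^*v,E^*v\in H^s\},$$
and let $F^s=H^s+DH^s+EH^s$ be the antidual of $V^{-s}$. Then $P:V^s\to F^s$ is bounded.

## 3. Concentration on the annulus

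A sequence in a Hilbert space is *null* if it converges weakly to $0$. Fix a cutoff $\chi_0$, supported in the coordinate neighbourhood and equal to $1$ near $A$.

**Lemma 3.**

*(a) $V\subset W$ continuously.*

*(b) If $C\equiv0$, then $C:V\to L^2$ is compact.*

*(c) The trace maps $v\mapsto(\chi_0v)|_{x=\pm r}$ are compact from $V$ to $L^2(dy\,dt)$. Every null sequence in $V$ satisfies*
$$\|Tv_n\|^2\ge\nu^2\|v_n\|^2+o(1).\tag{6}$$

*Proof.* Let $\Theta=-i(\Xi+\frac12\operatorname{div}\Xi)$. For smooth $v$, integration by parts and (2) give
$$\|Tv\|^2=\|Xv\|^2+\|Yv\|^2+\operatorname{Re}\langle\ell\Theta v,v\rangle+\operatorname{Re}\langle i(aX_0+bY_0)v,v\rangle.$$
The symbol of $\Theta$ is positive on $\Sigma^+$. Choose a self-adjoint $Q$ of order $\frac12$ with $Q^2=\Theta$ microlocally near $\Sigma^+$. Since $\ell Q^2+Q^2\ell=2Q\ell Q+[Q,[Q,\ell]]$, we get
$$\|Tv\|^2=\|Xv\|^2+\|Yv\|^2+\|\ell^{1/2}Qv\|^2+\operatorname{Re}\langle i(aX_0+bY_0)v+Rv,v\rangle.\tag{7}$$
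Here $R$ is the sum of an operator of order $-1$ and an operator of order $1$ microsupported off $\Sigma^+$.

Off $\Sigma^+$ the pair $(D^*,E^*)$ is elliptic, so the $V$ norm controls the $H^1$ norm microlocally there. Hence $\langle Rv,v\rangle$ is bounded by a multiple of $\|v\|_V^2$ and tends to $0$ along null sequences. Absorbing the terms containing $a$ and $b$ gives
$$\|Xv\|+\|Yv\|+\|\ell^{1/2}Qv\|\lesssim\|v\|_V.$$
This proves (a).

The operator $\ell Q$ is elliptic on $\Sigma^+\setminus\Gamma$. So every operator of order $0$ microsupported off $\Gamma$ maps $V$ into $H^{1/2}$. Modulo compact operators on $L^2$, any $C\equiv0$ is a norm limit of such operators. This proves (b).

For (c), it suffices to consider a smooth null sequence $v_n$. By (7) and (b),
$$\|Tv_n\|^2\ge\|X(\chi_0v_n)\|^2+o(1),\qquad (1-\chi_0)v_n\to0.$$
Let $N_n(x)$ be the $L^2$ norm of $\chi_0v_n$ on the slice with coordinate $x$. Since $X-\partial_x$ is skew-symmetric on each slice, $\|N_n'\|_{L^2}\le\|X(\chi_0v_n)\|$. Thus $N_n$ is bounded in $H^1(\mathbb R)$.

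By (b), $N_n\to0$ in $L^2(|x|\ge r+\varepsilon)$ for every $\varepsilon>0$. Every subsequence therefore has a further subsequence converging, uniformly and weakly in $H^1$, to some $N\in H^1_0(-r,r)$. It follows that $N_n(\pm r)\to0$. The Poincaré inequality $\|N'\|\ge\nu\|N\|$ gives (6). ∎

## 4. Estimates, and their failure at $\pm\nu$

Let $\chi$ be any smooth invariant function equal to $1$ near $A_0$.

**Proposition 4.** *Consider the estimate*
$$\|v\|_{V^s}\lesssim\|Pv\|_{F^s}+\|v\|_{s-1},\qquad v\in V^s.\tag{8}$$

*(i) It holds if $|s|<\nu$.*

*(ii) It holds for invariant $v$ if $|s|\notin\{\nu,2\nu,3\nu,\dots\}$.*

*(iii) It holds for invariant $v$ and every real $s$ if $\|\chi D^*v\|_s$ is added to the right side.*

*(iv) For $s=\pm\nu$ there is a null sequence in $V^s$ of smooth invariant functions with $\|v_n\|_s\to1$ and $\|Pv_n\|_{F^s}\to0$. It has the form $v_n=\Lambda^{-s}Cu_n$, where $u_n$ is null in $L^2$ and $C$ is a fixed operator of order $0$ microsupported as near $\Gamma$ as we wish.*

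*Proof.* Conjugate by $\Lambda^s$. If one of (i)–(iii) fails, there is a smooth null sequence in $V$ with $\|v_n\|_V=1$ and $P_sv_n\to0$ in $F^0$. It is invariant in cases (ii) and (iii). In case (iii) it also satisfies $\chi(T-is)v_n\to0$.

By (5) and Lemma 3(b),
$$o(1)=\operatorname{Re}\langle P_sv_n,v_n\rangle=\|Tv_n\|^2+\|E^*v_n\|^2-s^2\|v_n\|^2+o(1).$$
So we reach a contradiction once we show that $\|v_n\|\to0$. In case (i) this follows at once from (6).

**Step 1: localization.** Put
$$q_s(v,u)=\langle(T-is)v,(T+is)u\rangle.$$
Call an operator $C$ of order $0$ a *localizer* if $C=I$ microlocally near $\Gamma$ and $\operatorname{WF}(C)\cap\operatorname{WF}(E)=\emptyset$. A localizer maps $W$ boundedly into $V$. Up to a smoothing operator, $[T,C]=[T,C]C'$ for a larger localizer $C'$. Hence $[T,C]:W\to L^2$ is compact by Lemma 3(b), and the same holds for $C^*$. Together with (5), this shows that
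$$\langle P_sv,Cu\rangle-q_s(C^*v,u)\quad\text{and}\quad\langle P_sCu,v\rangle-q_s(u,C^*v)\tag{9}$$
are compact forms in $v\in V$ and $u\in W$. That is, they tend to $0$ when one argument is null and the other is bounded.

Fix a localizer $C$. Let $0\le\chi_\varepsilon\le1$ equal $1$ near $A$ and be supported in $\{|t|<\varepsilon,\ \chi_0=1\}$. Apply (9) to the localizer $C\chi_\varepsilon$, and put $v_n'=\chi_{\varepsilon_n}C^*v_n$. For fixed $\varepsilon$, all commutator errors tend to $0$ by Lemma 3(b). So if $\varepsilon_n\to0$ slowly enough, then:

- $v_n'$ is bounded in $W$ and supported in $|t|<\varepsilon_n$, and $\|v_n'-v_n\|\to0$;
- the traces of $v_n'$ at $x=\pm r$ tend to $0$;
- $q_s(v_n',u)\to0$ uniformly for $\|u\|_W\le1$;
- in case (iii), $\chi(T-is)v_n'\to0$.

**Step 2: the model problem.** Regard invariant functions on $|x|\le r$ as functions of $x$ with values in $L^2(\mathbb R_t)$. Put
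$$\partial=\partial_x+i(\kappa+\tfrac12),\qquad L=-t\partial_t-\tfrac12+\tfrac i2.$$
The operator $L$ is skew-adjoint on $L^2(\mathbb R)$. By (1), on such functions
$$Y=L,\qquad X=\partial+\tfrac t2\big(L-\tfrac{1+i}2\big).\tag{10}$$

Let $q^0_s$ be the form $q_s$ on the strip $|x|\le r$, with $T$ replaced by $-\partial+iL$. If $u$ vanishes at $x=\pm r$, the mixed terms cancel on integrating by parts, and
$$q_s^0(v,u)=\langle\partial v,\partial u\rangle+\langle(L-s)v,(L+s)u\rangle.$$
The Dirichlet eigenfunctions
$$\phi_k(x)=r^{-1/2}e^{-i(\kappa+1/2)x}\sin\big(k\nu(x+r)\big),\qquad k\ge1,$$
form an orthonormal basis of $L^2(-r,r)$. For $a_k=\int_{-r}^r v\,\overline{\phi_k}\,dx$ and $b\in\operatorname{Dom}L$, we obtain
$$q_s^0(v,\phi_kb)=k^2\nu^2\langle a_k,b\rangle+\langle(L-s)a_k,(L+s)b\rangle+\Big[\overline{\partial\phi_k(x)}\,\langle v(x),b\rangle\Big]_{-r}^{r}.\tag{11}$$

**Step 3: proof of (ii) and (iii).** Let $\chi_1(t)$ be a cutoff with small support, equal to $1$ near $0$. Extend $u=\chi_1\phi_kb$ by zero outside $|x|\le r$. For fixed $k$ we have $\|u\|_W\lesssim\|b\|+\|Lb\|$. By (10), replacing $q_s(v_n',u)$ by $q_s^0(v_n',\phi_kb)$ costs $O(\varepsilon_n)(\|b\|+\|Lb\|)$.

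Let $a_{k,n}$ be the coefficients of $v_n'$, and pass to a spectral representation $L=i\xi$. Step 1 and (11) give
$$\Big\|\frac{k^2\nu^2-(i\xi-s)^2}{1+|\xi|}\,a_{k,n}\Big\|\longrightarrow0.$$
The numerator equals $(k\nu+s-i\xi)(k\nu-s+i\xi)$. Hence $a_{k,n}\to0$ if $|s|\ne k\nu$, and $La_{k,n}\to0$ if $|s|=k\nu$.

By (10), $v_n'$ is bounded in $H^1((-r,r);L^2)$. Subtracting the linear interpolant of its traces, which tend to $0$, gives
$$\sum_{k>N}\|a_{k,n}\|^2\le O(N^{-2})+o(1).$$
In case (ii), it follows that $v_n'\to0$ in $L^2(|x|\le r)$. The mass outside this strip tends to $0$ by the proof of Lemma 3(c). This proves (ii).

In case (iii) it remains to treat $|s|=k\nu$. Then $v_n'=\phi_ka_n+o(1)$ in $L^2$, with $La_n\to0$. Take $\psi\in C_c^\infty(-r,r)$ supported close to $0$. For large $n$ we have $\chi=1$ on the support of $\psi a_n$, so
$$\begin{aligned}o(1)=\langle(T-is)v_n',\psi a_n\rangle&=\langle v_n',(\partial+iL+is)(\psi a_n)\rangle+o(1)\\&=-\|a_n\|^2\langle(\partial+is)\phi_k,\psi\rangle+o(1).\end{aligned}$$
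Since $|(\partial+is)\phi_k|=k\nu/\sqrt r$, we can choose $\psi$ to make the last pairing nonzero. Thus $a_n\to0$, which proves (iii).

**Step 4: proof of (iv).** Fix a nonzero $\psi\in C_c^\infty(1,2)$. Define $b_n$ by its Fourier transform, which vanishes for $\tau\le0$ and equals
$$\widehat b_n(\tau)=c\,n^{-1/2}\tau^{-(1+i)/2}\psi(n^{-1}\log\tau)\qquad(\tau>0).$$
Choose the constant $c$ so that $\|b_n\|=1$. The Fourier transform turns $L$ into $\tau\partial_\tau+(1+i)/2$. Hence $Lb_n\to0$. Also $tb_n\to0$, and $b_n$ is null. The functions $\chi_1b_n$ have the same three properties, and their norms tend to $1$.

Put $u_n=\phi_1\chi_1b_n$, extended by zero. This sequence is null in $W$. Its $L^2$ mass concentrates on $A$ in position, and escapes to infinity in the direction $+dt$ in frequency. Therefore $\|Cu_n-u_n\|\to0$ for every localizer $C$.

Let $v$ range over a bounded set of invariant elements of $V$. Since $tu_n$, $t\partial u_n$ and $tLu_n$ tend to $0$, (10) gives
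$$q_s(u_n,v)=\overline{q^0_{-s}(\chi_0v,u_n)}+o(1).$$
Apply (11) with $k=1$ and $b=\chi_1b_n$. The first two terms sum to $(\nu^2-s^2)\langle a_1,\chi_1b_n\rangle+o(1)=o(1)$. The boundary terms tend to $0$ because the trace maps are compact and $b_n$ is null. All of this is uniform in $v$.

By (9), $P_sCu_n\to0$ in $F^0$. Invariant test functions suffice here because $P_sCu_n$ is invariant. Finally, replace $u_n$ by a smooth invariant function within $1/n$ of it in $W$. ∎

We next turn these a priori estimates into regularity statements.

**Lemma 5.** *Let $s_0<s_1$, $v\in V^{s_0}$ and $Pv\in F^{s_1}$. Then $v\in V^{s_1}$ in each of the following cases:*

*(i) $[s_0,s_1]\subset(-\nu,\nu)$;*

*(ii) $v$ is invariant and $[s_0,s_1]$ contains no nonzero integer multiple of $\nu$;*

*(iii) $v$ is invariant and $\chi D^*v\in H^{s_1}$.*

*Proof.* For $0\le\varepsilon\le1$ and complex $|\zeta|\le1$, put $j(\lambda)=(\lambda/(1+\varepsilon\lambda))^\zeta$. For $C$ of order $1$, the standard commutator expansion is
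$$j(\Lambda)C=\sum_{k=0}^2\frac1{k!}(\operatorname{ad}_\Lambda^kC)\,j^{(k)}(\Lambda)+R,$$
with $R$ bounded from $H^{s-1}$ to $H^s$ uniformly in $\varepsilon$ and $\zeta$. For $\lambda\ge1$ we have $|j^{(k)}/j|\lesssim\lambda^{-k}$ and $|1/j|\lesssim\lambda$. So $j(\Lambda)Cj(\Lambda)^{-1}-C$ is uniformly bounded on $H^s$. It is holomorphic in $\zeta$ and vanishes at $\zeta=0$. Schwarz's lemma gives
$$\|j(\Lambda)Cj(\Lambda)^{-1}-C\|_{H^s\to H^s}\lesssim|\zeta|,\tag{12}$$
uniformly in $\varepsilon$ and locally uniformly in $s$.

Taking $\varepsilon=0$ shows that $P_s:V\to F^0$ and $(\chi D^*)_s:V\to L^2$ are norm continuous in $s$. Hence the relevant estimate of Proposition 4 holds with a single constant on $[s_0,s_1]$.

Now take $\varepsilon>0$, $\zeta=\delta=(s_1-s_0)/N$ with $N$ large, and $J=j(\Lambda)$. Suppose that $v\in V^s$ with $s_0\le s\le s_1-\delta$. Apply the estimate to $Jv\in V^s$. By (12), commuting $J$ past $D,D^*,E,E^*$ and $\chi D^*$ costs $O(\delta)\|Jv\|_{V^s}$, which can be absorbed. Thus
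$$\|Jv\|_{V^s}\lesssim\|JPv\|_{F^s}+\|Jv\|_{s-1},$$
with the additional term $\|J\chi D^*v\|_s$ in case (iii). The right side stays bounded as $\varepsilon\to0$, so $v\in V^{s+\delta}$. Repeat $N$ times. ∎

## 5. Proof of Theorem 1

Fix $\Pi$ of order $0$, equal to $I$ microlocally near $\Sigma^+$, with $\operatorname{WF}(\Pi)\cap\operatorname{WF}(E)=\emptyset$.

Let $f\in H^s$ with $s\ge0$. By closed range there is a unique $u\perp\ker D^*$ with
$$D^*u=f-S_0f,\qquad\|u\|\lesssim\|f\|.\tag{13}$$
Put $v=\Pi u\in V$. Both $u$ and $v$ are invariant if $f$ is.

By (4), $S_0f$ is microlocally smooth off $\Sigma^+$. So $u$ is microlocally in $H^{s+1}$ off $\Sigma$. Since $[D^*,\Pi]$ is microsupported off $\Sigma$, the function
$$f'=\Pi f+(I-\Pi)S_0f+[D^*,\Pi]u$$
lies in $H^s$. Moreover,
$$D^*v=f'-S_0f,\qquad Pv=Df'+(EE^*+e^{-\Lambda})\Pi u\in F^s.\tag{14}$$

### 5.1. Part (a)

If $s<\nu$, Lemma 5(i) gives $v\in V^s$. Then $S_0f=f'-D^*v\in H^s$, and $S_0$ is bounded on $H^s$ by the closed graph theorem.

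For the converse it suffices, by interpolation, to treat $s=\nu$. Suppose $S_0$ is bounded on $H^\nu$. For invariant $f\in H^\nu$, (14) and Lemma 5(iii) give $\Pi u\in V^\nu$. By the closed graph theorem, $\|\Pi u\|_{V^\nu}\lesssim\|f\|_\nu$.

Take $v_n=\Lambda^\nu Cu_n$ from Proposition 4(iv) with $s=-\nu$, choosing $C$ so that $\Pi=I$ near $\operatorname{WF}(C)$. The operators $(I-\Pi)^*DD^*\Lambda^\nu C$ and $(EE^*+e^{-\Lambda})\Pi$ are smoothing. Therefore, uniformly over invariant $f$ with $\|f\|_\nu\le1$,
$$\langle D^*v_n,f\rangle=\langle D^*v_n,D^*u\rangle=\langle DD^*v_n,u\rangle=\langle Pv_n,\Pi u\rangle+o(1)=o(1).$$
Thus $\|D^*v_n\|_{-\nu}\to0$. Proposition 4(iii) now gives $\|v_n\|_{-\nu}\to0$, a contradiction. ∎

### 5.2. A CR distribution that obstructs regularity

**Proposition 6.** *There is a nonzero invariant distribution $g$ with $Dg=0$ and the following property. If $f\in C^\infty(M)$ is invariant and $S_0f$ is of class $H^s$ near $A_0$ for some $s>\nu$, then $\langle g,f\rangle=0$.*

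*Proof.* **A singular null vector of $P$.** The operator $P:V^0\to F^0$ is symmetric, and it is injective by positivity. It has closed range by Proposition 4(i). Hence it is invertible.

Fix $s\in(\nu,2\nu)$ and restrict all spaces to invariant elements. By Proposition 4(ii), $P:V^s\to F^s$ has closed range. Suppose it were onto. Then $P^{-1}$, $P^{-1}D$ and $P^{-1}E$ would be bounded on both $H^0$ and $H^s$, hence on $H^\nu$. This would give $\|v\|_\nu\lesssim\|Pv\|_{F^\nu}$, contradicting Proposition 4(iv).

By duality there is a nonzero invariant $\gamma\in V^{-s}$ with $P\gamma=0$. By Lemma 5(ii), $\gamma\in V^{-s}$ for every $s>\nu$. By injectivity, $\gamma\notin V^0$.

**Construction of $g$.** Ellipticity gives $\operatorname{WF}(\gamma)\subset\Sigma^+$. Hence
$$\alpha:=DD^*\gamma=-(EE^*+e^{-\Lambda})\gamma$$
is smooth. We use the standard fact that two distributions with disjoint wave front sets can be paired, and that operators can be moved across this pairing.

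If $k\in L^2$ and $D^*k=0$, then $\operatorname{WF}(k)\subset\Sigma^-$ by (4). So $\langle\alpha,k\rangle=\langle D^*\gamma,D^*k\rangle=0$. By closed range, $\alpha=Dg_1$ for a unique $g_1\in L^2$ orthogonal to $\ker D$. Put
$$g=D^*\gamma-g_1.$$
Then $g$ is invariant and $Dg=0$. If $g$ were zero, then $D^*\gamma\in L^2$, and Lemma 5(iii) would give $\gamma\in V^0$. So $g\ne0$.

**Orthogonality.** Let $f$ and $s$ be as in the statement. Choose $\chi$ with $\chi S_0f\in H^s$, and take $u$ and $v=\Pi u$ as in (13). By (14) and Lemma 5(iii), $v\in V^s$.

The function $DD^*u=Df$ is smooth, so $u$ is microlocally smooth off $\Sigma$. Hence $DD^*v$ and $DD^*(u-v)$ are both smooth. We have
$$\langle\gamma,DD^*v\rangle=\langle\alpha,v\rangle,\qquad\langle\gamma,DD^*(u-v)\rangle=\langle\alpha,u-v\rangle.$$
The first identity follows by density, because $\gamma\in V^{-s}$ and $v\in V^s$. The second holds because $\operatorname{WF}(u-v)$ misses $\Sigma^+$. Adding them gives
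$$\langle D^*\gamma,f\rangle=\langle\gamma,Df\rangle=\langle\alpha,u\rangle.$$
Since $g_1\perp\ker D$, we also have $\langle g_1,f\rangle=\langle g_1,D^*u\rangle=\langle\alpha,u\rangle$. Subtracting, $\langle g,f\rangle=0$. ∎

### 5.3. Part (b)

Put $\Phi=KG^{-1}g$. By (F2), this is a holomorphic function that does not vanish identically, and $\Phi(p)=\langle g,e_p\rangle$.

Let $k_p^0$ be the average of $k_p$ over rotations in $w$. Apply Proposition 6 to the average of $e_p$. By (3) and the pseudolocality of $G$, we obtain:

> $(*)$ If $\Phi(p)\ne0$ and $s>\nu$, the boundary value of $k_p^0$ is not of class $H^{s-\kappa}$ in any neighbourhood of $A_0$.

Hence $k_p\notin H^s$ for $s>\nu$, using (F1) in the Bergman case. For $s<\nu$, part (a) gives $k_p\in H^s$. ∎

### 5.4. Part (c)

Suppose $\Phi(p)\neq0$ and $k_p\in L^q$, with $q$ in the stated range. We may take $q<\infty$. The condition on $q$ says
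$$\mu:=\frac{1+2\kappa}q<\frac12+\kappa-\nu.\tag{15}$$
The function $f=k_p^0$ is also in $L^q$, and
$$\int_{\Omega\cap\{|z|<\varepsilon\}}|f|^q\,dV\lesssim\varepsilon^{1-2\kappa}.\tag{16}$$
For $B$ this is immediate. For $S$, the Poisson integral of an $L^q$ function has bounded $L^q$ norms on surfaces parallel to $M$. Since $\operatorname{dist}((z,w),M)\le|z|$ in $\Omega$, (16) follows.

On $\Omega\cap\{|x|<r\}$, where $x=\log|w|^2$, let $\zeta=\log z$ be the branch with $|\operatorname{Im}\zeta-x|<\pi/2$. This region is given by $|z|<2\cos(\operatorname{Im}\zeta-x)$, so the fibres of $\zeta$ are connected annuli. Since $f$ is holomorphic and invariant, $f=F(\zeta)$ with $F$ holomorphic.

Let $|\operatorname{Im}\zeta|\le\pi/2+r/2$, with $|z|$ small. The region then contains the product of a disc of fixed radius about $\zeta$ with a $w$-annulus whose area is bounded below. The mean value inequality and (16) give $|z|^2|F(\zeta)|^q\lesssim|z|^{1-2\kappa}$, that is, $|F(\zeta)|\lesssim|z|^{-\mu}$. By Cauchy's estimates, every derivative of $F$ satisfies such a bound on $|\operatorname{Im}\zeta|\le\pi/2+r/4$.

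On $M$ near $A_0$ we have $z=-2ite^{ix}/(2-it)$. So there, for $t\neq0$,
$$|\nabla^kf|\lesssim|t|^{-\mu-k}\qquad(k\ge0).$$
Since $\mu<1$, dominated convergence shows that this integrable function is the distributional boundary value of $f$.

Localize near $A_0$ and decompose smoothly into pieces supported where $|t|\approx2^{-j}$. For $\sigma>-\frac12$, the $j$-th piece has $H^\sigma$ norm $O(2^{j(\mu+\sigma-1/2)})$. For $\sigma\ge0$ this follows by interpolation, and for $\sigma<0$ by duality and Hardy's inequality.

Thus $f\in H^\sigma$ near $A_0$ for all $\sigma<\frac12-\mu$. By (15) we may take $\sigma>\nu-\kappa$, which contradicts $(*)$. ∎

## 6. Proof of Theorem 2

The idea is to give the Levi form a sequence of tiny bumps. At a suitable very high frequency, each bump acts like a logarithmic pole at the borderline of square integrability.

### The domain

For $k\ge4$ put
$$w_k=2^{-k},\qquad r_k=2^{-k-3},\qquad\varepsilon_k=2^{-k^2},\qquad n_k=2^{k^3}.$$
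The discs $\mathbb D_k=\{|w-w_k|<2r_k\}$ are disjoint and lie in $\{|w|<1/4\}$.

Let $\varphi_0=-\frac12\log(1-|w|^2)$ on the unit disc $\mathbb D$. Choose $\mu_0\in C^\infty(\mathbb D)$, positive off $0$, equal to $e^{-1/|w|^2}$ for $|w|\le1/4$ and to $\Delta\varphi_0$ for $|w|\ge1/2$. Let $\theta\in C_c^\infty(\mathbb D)$ be radial and nonnegative, with integral $1$. Put
$$\mu=\mu_0+\sum_{k\ge4}\frac{2\pi}{n_k\varepsilon_k^2}\,\theta\Big(\frac{w-w_k}{\varepsilon_k}\Big).$$
The $k$-th term has $C^j$ norm $O(2^{(j+2)k^2-k^3})$, so $\mu$ is smooth.

Let $\psi\in C^\infty(\mathbb C)$ be the Newtonian potential of $\mu-\Delta\varphi_0\in C_c^\infty(\mathbb D)$. Put $\varphi=\varphi_0+\psi$, so that $\Delta\varphi=\mu$. Define
$$\Omega_*=\{|z|^2e^{2\psi(w)}+|w|^2<1\}=\{w\in\mathbb D,\ |z|<e^{-\varphi(w)}\}.$$
The first description shows that $\Omega_*$ is smooth and bounded, and strictly pseudoconvex at boundary points with $z=0$. At the other boundary points the Levi form is a positive multiple of $\mu(w)$. So $\Omega_*$ is pseudoconvex, and strictly so off the circle over $w=0$.

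The functions $n_k\mu_0$ are bounded on $\mathbb D_k$, uniformly in $k$. The potential of $n_k$ times the $k$-th bump is $\log d_k+O(1)$, where $d_k=\max(|w-w_k|,\varepsilon_k)$. Hence there are holomorphic functions $h_k$ on $\mathbb D_k$ with
$$n_k\varphi=\log d_k+\operatorname{Re}h_k+O(1)\quad\text{on }\mathbb D_k.\tag{17}$$
Here and below, constants do not depend on $k$.

### Reduction to one variable

Let $R=e^{-\varphi}$. Put $\omega=R^2$ in the Bergman case and $\omega=(R^2+\frac14|\nabla R^2|^2)^{1/2}$ in the Szegő case. In both cases $\omega$ is bounded above on $\mathbb D$ and bounded below on $|w|\le1/4$.

Up to a factor depending only on $n$ and $q$, the $L^q$ norm of $z^nf(w)$ on $\Omega_*$, respectively on its boundary, is
$$\|f\|_{n,q}=\Big(\int_{\mathbb D}|fe^{-n\varphi}|^q\,\omega\,dA\Big)^{1/q}.$$
Let $\mathcal A_n$ be the space of holomorphic $F$ on $\mathbb D$ with $\|F\|_{n,2}<\infty$. The elements of the Bergman or Hardy space that are homogeneous of degree $n$ in $z$ are exactly the functions $z^nF$ with $F\in\mathcal A_n$. In the Hardy case this uses the density of polynomials in $\mathcal A_n$, whose weight is comparable to $(1-|w|^2)^n$ for each fixed $n$.

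By rotation invariance in $z$, the projection therefore sends $z^nf$ to $z^nP_nf$, where $P_n$ is the orthogonal projection onto $\mathcal A_n$. If the projection were bounded on $L^q$, we would have
$$\|P_nf\|_{n,q}\lesssim\|f\|_{n,q}\tag{18}$$
uniformly in $n$.

### Failure of (18)

Let $1\le q<2$ and $n=n_k$. Consider the functional
$$\lambda(F)=F(w_k)e^{-h_k(w_k)}\qquad(F\in\mathcal A_n).$$
We first bound its norm from below.

Take $\chi_k\in C_c^\infty(\mathbb D_k)$ with $0\le\chi_k\le1$, equal to $1$ for $|w-w_k|\le r_k$, and with $|\nabla\chi_k|\lesssim r_k^{-1}$. Apply Hörmander's $L^2$ estimate on $\mathbb D$ with the subharmonic weight $2n\varphi+2\log|w-w_k|$. Its constant does not depend on the weight. It gives $u$ with $\bar\partial u=e^{h_k}\bar\partial\chi_k$ and, by (17),
$$\int\frac{|u|^2e^{-2n\varphi}}{|w-w_k|^2}\,dA\lesssim\int\frac{|\bar\partial\chi_k|^2}{d_k^2\,|w-w_k|^2}\,dA\lesssim r_k^{-4}.$$
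Since $u$ is holomorphic near $w_k$, this forces $u(w_k)=0$. So $F=\chi_ke^{h_k}-u$ is holomorphic, $\lambda(F)=1$, and
$$\|F\|_{n,2}^2\lesssim\log(1/\varepsilon_k)+r_k^{-4}\lesssim r_k^{-4}.$$
Consequently the element $F_k\in\mathcal A_n$ representing $\lambda$ satisfies $\lambda(F_k)=\|\lambda\|^2\gtrsim r_k^4$. By (17), the bound $d_k\le1$ and the mean value inequality,
$$\|F_k\|_{n,q}\gtrsim\Big(\int_{\mathbb D_k}|F_ke^{-h_k}|^q\,dA\Big)^{1/q}\gtrsim r_k^{2/q}\lambda(F_k)\gtrsim r_k^6.$$

On the other hand, the mean value property shows that $F_k=P_nf_k$, where
$$f_k=\frac{\mathbf 1_{\{|w-w_k|<\varepsilon_k\}}}{\pi\varepsilon_k^2}\cdot\frac{\overline{e^{-h_k}}\,e^{2n\varphi}}{\omega}.$$
By (17), $|f_k|e^{-n\varphi}\approx\varepsilon_k^{-1}$ on the support of $f_k$. Hence $\|f_k\|_{n,q}\approx\varepsilon_k^{2/q-1}$, and
$$\frac{\|P_{n_k}f_k\|_{n_k,q}}{\|f_k\|_{n_k,q}}\gtrsim2^{(2/q-1)k^2-6k}\longrightarrow\infty.$$
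So (18) fails, and both projections are unbounded on $L^q$ for $1\le q<2$. By self-adjointness they are also unbounded for $2<q\le\infty$. ∎
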